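# A single real can destroy the tree property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that adding one Cohen real can destroy the tree property at $\aleph_2$, can destroy the tree property at $\aleph_{\omega+1}$, and can create a Kurepa tree over a model with none. In fact, from a weakly compact cardinal we construct a model of the tree property at $\aleph_2$ such that every cardinal-preserving extension with a new real has a special $\aleph_2$-Aronszajn tree.

## 1. Introduction

The tree property $\mathrm{TP}(\kappa)$ says that every tree of height $\kappa$ with levels of size $<\kappa$ has a cofinal branch. At an inaccessible cardinal it is equivalent to weak compactness, so small forcing preserves it. It has been open whether even a single Cohen real must preserve it at accessible cardinals.

Hayut and Müller [5, §2] proved that a Cohen real preserves $\mathrm{TP}(\kappa)$ if $\nu^{\aleph_0}<\kappa$ for all $\nu<\kappa$. They record the remaining case as open, naming $\aleph_2$ and $\aleph_{\omega+1}$.

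**Previous results.** Unger [18] and Honzik–Stejskalová [7] showed that large classes of ccc posets preserve $\mathrm{TP}(\aleph_2)$ over Mitchell's model. Honzik, Lambie-Hanson and Stejskalová [6] showed that Cohen forcing always preserves the stronger guessing model property GMP. In the other direction, the best results were these.

- Rinot [17] showed that a small cofinality-preserving forcing can add a special $\aleph_{\omega_1+1}$-Aronszajn tree to a model with no special ones.
- Hayut and Magidor [4] showed that collapsing $\aleph_1$ can destroy $\mathrm{TP}(\aleph_{\omega+1})$. They asked whether a small cardinal-preserving forcing, or a Cohen real, can do so [4, Questions 2 and 3].
- Krueger and Stejskalová [9], answering a question of Jin and Shelah [8], showed that forcing with a Suslin tree can create a Kurepa tree over a model with none.
- Lambie-Hanson and Stejskalová [12] showed in 2026 that a ccc forcing can destroy GMP. They asked whether any ccc forcing can destroy $\mathrm{TP}(\aleph_2)$ [12, Question 6.1, second part]. They also asked whether a Cohen real can destroy $\mathrm{TP}(\aleph_2)$ or the failure of the Kurepa Hypothesis [12, Question 6.3].

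**New results.** All of these questions have positive answers.

**Theorem A.** *If there is a weakly compact cardinal, there is a forcing extension $V^*$ satisfying $\mathrm{TP}(\aleph_2)$ with the following property. Every outer model of $V^*$ with the same $\aleph_1$ and $\aleph_2$ and a new real satisfies $\square_{\omega_1,\omega}$, and hence has a special $\aleph_2$-Aronszajn tree. If the cardinal is supercompact, $V^*$ also satisfies the super tree property $\mathrm{ITP}(\aleph_2)$.*

**Theorem B.** *Suppose that $\kappa=\kappa^{<\kappa}$ is uncountable, that $\nu^{\aleph_0}\ge\kappa$ for some $\nu<\kappa$, and that $\mathrm{Add}(\kappa,1)$ forces $\mathrm{TP}(\kappa)$. Then there is a cardinal-preserving extension, with no new sequences of length $<\kappa$, in which $\mathrm{TP}(\kappa)$ holds and every forcing of size $<\kappa$ that adds a real adds a $\kappa$-Suslin tree.*

**Theorem C.** *If there are infinitely many supercompact cardinals, there is a forcing extension in which $\aleph_\omega$ is a strong limit, $\mathrm{TP}(\kappa)$ holds for $\kappa=\aleph_{\omega+1}$, and every forcing of size $<\kappa$ that adds a real adds a $\kappa$-Suslin tree.*

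**Theorem D.** *If there is an inaccessible cardinal, there is a forcing extension $V^*$ with CH and no Kurepa trees such that every outer model of $V^*$ with the same $\aleph_1$ and $\aleph_2$ and a new real has a Kurepa tree.*

The weakly compact cardinal in Theorem A and the inaccessible in Theorem D are optimal, by classical results of Silver and Solovay. The hypothesis on $\nu$ in Theorem B is exactly the negation of the hypothesis of Hayut and Müller.

**Method.** We generically add a square sequence or tree that depends on a real parameter. Each initial piece is defined only modulo countable sets of parameters, so the whole object can be evaluated at any new real. A second forcing threads the object and restores the tree property. The main lemma says that this second forcing adds no branches to trees with small levels.

The pattern of adding an object and then threading it comes from Kunen [10] and Cummings–Foreman–Magidor [3]. Our threading poset is a relative of the termspace tree of [5], and the main lemma ends with a version of Silver's splitting argument. The new step is to localize the splitting at one ground-model real and to glue along neighbourhoods shrinking to that real.

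**Conventions.** Stronger conditions are smaller. A poset is $\kappa$-closed if decreasing sequences of length $<\kappa$ have lower bounds. Outer models are transitive models of ZFC with the same ordinals.

A $\square_{\omega_1,\omega}$-sequence assigns to each limit $\alpha<\omega_2$ a nonempty countable family $\mathcal C_\alpha$ of clubs in $\alpha$ of order type $\le\omega_1$, such that $C\cap\beta\in\mathcal C_\beta$ whenever $\beta<\alpha$ is a limit point of $C\in\mathcal C_\alpha$. By a theorem of Jensen, such a sequence yields a special $\aleph_2$-Aronszajn tree.

**Fact 1** (see [2, §14]). *Let $\theta$ be regular and let $\lambda=\lambda^{<\theta}\ge\theta$. Every atomless separative $\theta$-closed poset of size $\lambda$ that forces $|\lambda|=\theta$ is forcing equivalent to $\mathrm{Col}(\theta,\lambda)$.*

## 2. The branch lemma

### Sections

Let $\mathbb B$ be the $\sigma$-complete Boolean algebra of Borel subsets of $2^\omega$ modulo countable sets. We represent each element by one chosen Borel code. "Almost all" means all but countably many. A *partition* is a countable disjoint family in $\mathbb B$ with join $1$.

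A *section* is a function with values in $\mathbb B$. For $b\in\mathbb B$, write $t\supseteq_b s$ if $\operatorname{dom}t\supseteq\operatorname{dom}s$ and $t(y)\wedge b=s(y)\wedge b$ for all $y\in\operatorname{dom}s$. We then say that $t$ *extends $s$ on $b$*. If $t$ extends $s$ on every piece of a partition, then $t\supseteq s$.

If the sections $t_n$ have a common domain and $\langle b_n\rangle$ is a partition, their *gluing* $\sum_n b_nt_n$ is the section $y\mapsto\bigvee_n(b_n\wedge t_n(y))$. For a set $F$ of sections with a common domain, $\overline F$ is the set of all gluings of members of $F$. It is closed under gluing.

Let $x\in2^\omega\setminus V$ lie in an outer model. If a Borel statement coded in $V$ holds of almost all reals in $V$, then it holds of $x$. Indeed, "every exception occurs in this countable list" is $\Pi^1_1$ and hence absolute. So "$x\in b$" is well defined for $b\in\mathbb B$, and $x$ lies in exactly one piece of each partition in $V$. Put
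$$t^x=\{y\in\operatorname{dom}t: x\in t(y)\},\qquad F^x=\{t^x:t\in F\}.$$
A gluing evaluates at $x$ to the value of one of its pieces. Therefore
$$\overline F^{\,x}=F^x.\tag{1}$$

### Good pairs

Let $\nu$ be an infinite cardinal and let $Q$ be a poset adding no new $\nu$-sequences of ordinals. Let $\dot T$ be a $Q$-name for a nonempty set of ground-model sections that is closed under gluing. We order $\dot T$ by reverse inclusion.

The pair $(Q,\dot T)$ is **$\nu$-good** if to each $q\in Q$ one can assign a set $\mathrm{Top}(q)$ of sections, each forced by $q$ into $\dot T$, so that the following hold.

- **(G1)** If $q\Vdash t_i\in\dot T$ for all $i<\nu$, there are $q'\le q$ and $t_i'\supseteq t_i$ in $\mathrm{Top}(q')$, all with the same domain.
- **(G2)** Let $\langle q_\xi:\xi<\eta\rangle$ be decreasing, where $\eta\le\nu$ is a limit ordinal. For each $i<\nu$, let $\xi_i<\eta$ and let $\langle t^i_\xi:\xi_i\le\xi<\eta\rangle$ be $\subseteq$-increasing with $t^i_\xi\in\mathrm{Top}(q_\xi)$. Then the $q_\xi$ have a lower bound $q$ such that $\bigcup_\xi t^i_\xi\in\mathrm{Top}(q)$ for all $i$.

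**Lemma 2 (branch lemma).** *Let $(Q,\dot T)$ be $\nu$-good, let $E\in V$ be $\nu^+$-closed, and let $H$ be $Q$-generic. In $V[H]$ put $P=T\times E$. Then the following hold over $V[H]$.*

*(a) $P$ adds no new $\nu$-sequences of ordinals.*

*(b) Let $\theta$ be an ordinal and let $\langle S_z:z\in[\theta]^{\le\nu}\rangle\in V[H]$ satisfy $|S_z|<\nu^{\aleph_0}$. If $d\subseteq\theta$ lies in a $P$-generic extension and $d\cap z\in S_z$ for all $z$, then $d\in V[H]$.*

*(c) $P$ adds no cofinal branch to a tree whose height has cofinality $>\nu$ and whose levels have size $<\nu^{\aleph_0}$.*

*Proof.* Part (c) follows from (b). A set $z$ of at most $\nu$ nodes lies below some level. Let $S_z$ consist of the traces on $z$ of the predecessor sets of the nodes on that level.

We will repeatedly use the following fact in $V[H]$.

$(*)$ Given $t_n\in T$ and a partition $\langle b_n\rangle$, some $t\in T$ extends $t_n$ on $b_n$ for every $n$.

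To see this, extend the $t_n$ to a common domain, using (G1) and genericity, and then glue.

**Step 1: distributivity.** We show that in $V[H]$, any $\nu$ dense open subsets of the full-support power $P^\nu$ have dense intersection. This gives (a).

Suppose $q$ forces that $\vec p\in P^\nu$ and that $\dot O_\xi$ is dense open for each $\xi<\nu$. In $V$, build decreasing sequences $q_\xi\le q$ and $\vec p_\xi\le\vec p$, for $\xi\le\nu$, such that all sections of $\vec p_\xi$ lie in $\mathrm{Top}(q_\xi)$ and $q_{\xi+1}\Vdash\vec p_{\xi+1}\in\dot O_\xi$. Start with (G1). At successor steps, decide an extension in $\dot O_\xi$, which necessarily lies in $V$, and apply (G1). At limits, use (G2) and the closure of $E$. Then $q_\nu$ forces $\vec p_\nu$ into the intersection.

**Step 2: localizing at a real.** Work in $V[H]$, and suppose that $p^*\in P$ forces $\dot d$ to be a counterexample to (b). Two conditions are *separated at $y$* if they decide "$y\in\dot d$" in opposite ways. They are *separated* if this holds for some $y$.

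Say that a clopen set $U\subseteq2^\omega$ *splits below $p$* if there are separated conditions $(t_0,e_0),(t_1,e_1)\le p$ and an $s\in T$ that extends both $t_0$ and $t_1$ on $\neg U$. This property passes to larger clopen sets. Since $\dot d$ is forced to be new, $2^\omega$ splits below every $p\le p^*$.

We claim that if $U\cup U'$ splits below $p=(t,e)$, then so does $U$ or $U'$. We may assume that $U$ and $U'$ are disjoint. Let $p_i=(t_i,e_i)$ for $i<2$ and $s$ be witnesses, with $p_0,p_1$ separated at $y$. By $(*)$, choose $t_2$ extending $t_1$ on $U$, $t_0$ on $U'$, and $s$ elsewhere. Then
$$t_2\supseteq t,\qquad t_2\supseteq_{\neg U}t_0,\qquad t_2\supseteq_{\neg U'}t_1.$$
Take $p_2\le(t_2,e)$ deciding "$y\in\dot d$". If $p_2$ is separated from $p_0$, then $U$ splits below $p$, with the section of $p_2$ as witness. Otherwise $p_2$ is separated from $p_1$, and $U'$ splits below $p$. This proves the claim.

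There are countably many clopen sets. By Step 1, fix $p\le p^*$ such that each clopen set either does not split below $p$ or splits below every extension of $p$. By the claim, no finite family of sets of the first kind covers $2^\omega$. By compactness, some $r\in2^\omega$ belongs to none of them. Note that $r\in V$. Put
$$U_n=\{x:x{\restriction}n=r{\restriction}n\},\qquad A_n=U_n\setminus U_{n+1}.$$
Every $U_n$ splits below every extension of $p$. Moreover, $\langle A_n:n<\omega\rangle$ is a partition, because $\{r\}$ is zero in $\mathbb B$.

**Step 3: arrays.** An *$n$-array* is a family $a=\langle(u_\sigma,e_\sigma):\sigma\in\nu^{\le n}\rangle$ of conditions below $p$ whose sections have a common domain. For $\sigma\in\nu^n$ define
$$p_\sigma(a)=\Big(\sum_{k<n}A_k\,u_{\sigma\restriction k}+U_n\,u_\sigma,\ \ e_\sigma\Big)\le p.$$
Strengthening an array coordinatewise strengthens each $p_\sigma(a)$.

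*Claim.* For every $n$-array $a$ there is an $(n+1)$-array $a'$, coordinatewise below $a$ on $\nu^{\le n}$, such that for each $\sigma\in\nu^n$ the conditions $p_{\sigma^\frown i}(a')$, $i<\nu$, are pairwise separated and below $p_\sigma(a)$.

First copy the entry at each $\sigma\in\nu^n$ to all $\sigma^\frown i$. This gives an $(n+1)$-array $a^0$ with $p_{\sigma^\frown i}(a^0)=p_\sigma(a)$. Any $\nu$ sections in $T$ can be extended to a common domain. So by Step 1 it suffices to show that any $(n+1)$-array $c=\langle(u_\tau,e_\tau)\rangle$ can be strengthened to separate one given pair $\sigma^\frown i\ne\sigma^\frown i'$.

Write $U=U_{n+1}$. The sections of $p_{\sigma^\frown i}(c)$ and $p_{\sigma^\frown i'}(c)$ agree on $\neg U$. Choose $(t_0,e_0),(t_1,e_1)\le p_{\sigma^\frown i}(c)$, separated at some $y$, and $s\in T$ extending $t_0$ and $t_1$ on $\neg U$. By $(*)$ there is $(t',e')\le p_{\sigma^\frown i'}(c)$ with $t'\supseteq_{\neg U}s$. Strengthen it to decide "$y\in\dot d$". It is then separated from $(t_\varepsilon,e_\varepsilon)$ for some $\varepsilon<2$.

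Using $(*)$, strengthen $c$ as follows.

- For each $k\le n$, replace $u_{\sigma\restriction k}$ by a section extending $t'$ on $A_k$ and $u_{\sigma\restriction k}$ on $\neg A_k$.
- Replace $u_{\sigma^\frown i}$ by a section extending $t_\varepsilon$ on $U$ and $u_{\sigma^\frown i}$ on $\neg U$. Replace $e_{\sigma^\frown i}$ by $e_\varepsilon$.
- Replace $u_{\sigma^\frown i'}$ by a section extending $t'$ on $U$ and $u_{\sigma^\frown i'}$ on $\neg U$. Replace $e_{\sigma^\frown i'}$ by $e'$.

Each new section extends the old one everywhere. Extend all sections to a common domain and call the result $c'$. Then $p_{\sigma^\frown i'}(c')\le(t',e')$. Also $p_{\sigma^\frown i}(c')\le(t_\varepsilon,e_\varepsilon)$, since $t'\supseteq_{\neg U}t_\varepsilon$. This proves the Claim.

**Step 4: fusion.** Return to $V$, and let $q$ force everything established so far about $\dot d$, $p$ and $r$. The conclusion of the Claim persists when $a'$ is strengthened. So by the Claim and (G1), we can recursively choose decreasing $q_n\le q$, $n$-arrays $a_n\in V$, and sets $z_n\in[\theta]^{\le\nu}$ such that:

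- all sections of $a_n$ lie in $\mathrm{Top}(q_n)$;
- $q_{n+1}$ forces that $a_{n+1}$ satisfies the Claim for $a_n$, with all the required separations occurring at points of $z_n$.

For $\sigma\in\nu^{<\omega}$, let $u^\omega_\sigma$ be the union of the sections at coordinate $\sigma$ of the arrays $a_n$, $n\ge|\sigma|$. There are only $\nu$ such coordinates. By (G2), some lower bound $q_\omega$ of the $q_n$ forces every $u^\omega_\sigma$ into $\dot T$.

Pass to a generic extension containing $q_\omega$, and put $z=\bigcup_nz_n$. For $f\in\nu^\omega$, use $(*)$ to choose $t_f\in T$ extending $u^\omega_{f\restriction k}$ on $A_k$ for every $k$. The conditions $p_{f\restriction n}(a_n)$ decrease with $n$. For each $k$, the section $t_f$ extends their sections on $A_k$ for all $n>k$, hence for all $n$. Since the $A_k$ form a partition, $t_f$ extends all these sections outright. Choosing also a lower bound in $E$, we obtain a lower bound $p_f\in P$ for the conditions $p_{f\restriction n}(a_n)$.

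For $f\ne f'$, the conditions $p_f$ and $p_{f'}$ are separated at a point of $z$. Extend each $p_f$ to decide which member of $S_z$ equals $\dot d\cap z$. This gives $\nu^{\aleph_0}$ distinct members of $S_z$, a contradiction. ∎

## 3. Proof of Theorem A

### A square sequence with a real parameter

In this subsection assume $2^{\aleph_0}=2^{\aleph_1}=\aleph_2=\kappa$.

Let $\alpha<\kappa$ have cofinality $\omega$. A *thread of length $\alpha$* is a section $t$ with domain $\alpha$ such that:

- its support $\{\xi:t(\xi)\ne0\}$ is countable;
- $t^x$ is closed and unbounded in $\alpha$ for almost all $x$.

For $x\in V$, the set $t^x$ is computed from Borel representatives of the countably many nonzero values. The choice of representatives affects only countably many $x$. A gluing of threads is a thread.

A condition in $Q$ is a sequence $q=\langle F_\alpha:\alpha\le\gamma_q,\ \operatorname{cf}\alpha=\omega\rangle$, where the *height* $\gamma_q<\kappa$ has cofinality $\omega$, and each $F_\alpha$ is a nonempty countable set of threads of length $\alpha$. Writing $T_q=\bigcup_\alpha\overline{F_\alpha}$, we require:

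- **(S1)** For each $t\in F_\alpha$ and almost all $x$, every limit point $\beta<\alpha$ of $t^x$ satisfies $t^x\cap\beta\in F_\beta^x$.
- **(S2)** For each $\delta<\gamma_q$ of cofinality $\omega_1$, there is a $\subseteq$-increasing $\omega_1$-sequence in $T_q$ whose lengths are cofinal in $\delta$.

For a given $t$, the statement in (S1) involves only countably many ordinals and Borel sets, so it is Borel in $x$. The same is true of "$t^x$ is club in $\alpha$". Property (S1) passes to all $t\in T_q$.

Order $Q$ by end-extension. For a generic $H$ let $T=\bigcup_{q\in H}T_q$. Put
$$\mathrm{Top}(q)=\overline{F_{\gamma_q}},\qquad D=\{(q,t):t\in\mathrm{Top}(q)\}\subseteq Q*\dot T.$$

**Lemma 3.** *$Q$ adds no new $\omega_1$-sequences of ordinals and preserves cardinals. The heights in a generic filter are unbounded in $\kappa$. The pair $(Q,\dot T)$ is $\omega$-good, and $Q*\dot T$ is forcing equivalent to $\mathrm{Add}(\omega_1,1)$.*

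*Proof.* We use three constructions.

(i) Suppose $t_i\in T_q$ has length $\alpha_i$, for $i<\omega$, and let $\gamma=\gamma_q$. Extend $t_i$ to length $\gamma+\omega$ by giving it value $1$ on $\{\alpha_i\}\cup[\gamma,\gamma+\omega)$ and value $0$ at the other new points. Taking these extensions as $F_{\gamma+\omega}$ gives a condition below $q$.

(ii) Suppose we are given sequences as in (G2). If the heights are eventually constant, there is nothing to do. Otherwise let $\gamma$ be their supremum, and let $F_\gamma$ consist of the countably many unions. These are threads satisfying (S1). This proves (G2) and shows that $D$ is $\omega_1$-closed.

(iii) Suppose $\langle(q_\xi,t_\xi):\xi<\omega_1\rangle$ is strictly decreasing in $D$, with heights converging to $\delta$. To $\bigcup_\xi q_\xi$ add $F_{\delta+\omega}=\{t\}$, where $t$ is $0$ below $\delta$ and $1$ on $[\delta,\delta+\omega)$. The result is a condition, since the $t_\xi$ witness (S2) at $\delta$.

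By (i)–(iii), any $\aleph_1$ dense open subsets of $Q$ have dense intersection. It follows by induction on $\gamma<\kappa$ that the conditions of height at least $\gamma$ are dense. Together with (i), this gives (G1) and the density of $D$. Since $|Q|=\kappa$, cardinals are preserved.

The poset $D$ is atomless, separative and of size $\kappa$. A generic filter on $T$ is a chain whose lengths are cofinal in $\kappa$. Each of its members has only countably many proper initial segments in $T$, because their lengths lie in its support. So the chain has order type $\omega_1$, and $\kappa$ is collapsed. By Fact 1, $D$ is equivalent to $\mathrm{Col}(\omega_1,\kappa)$. So is $\mathrm{Add}(\omega_1,1)$, since $2^{\aleph_0}=\kappa$. ∎

**Lemma 4.** *Let $H$ be $Q$-generic. Every outer model of $V[H]$ with the same $\aleph_1$ and $\aleph_2$ and a new real $x$ satisfies $\square_{\omega_1,\omega}$.*

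*Proof.* For $\operatorname{cf}\alpha=\omega$ put $\mathcal C_\alpha=F_\alpha^x$. For $\operatorname{cf}\delta=\omega_1$, choose in $V[H]$ a sequence $\langle t_\xi\rangle$ as in (S2), and put $\mathcal C_\delta=\{\bigcup_\xi t_\xi^x\}$.

The real $x$ satisfies every ground-model Borel statement that holds almost everywhere. So the members of $\mathcal C_\alpha$ are countable clubs. The member of $\mathcal C_\delta$ is a union of countable clubs that end-extend one another, so it is a club of order type $\omega_1$. Coherence follows from (S1). ∎

### The tree property

Let $\kappa$ be weakly compact and let $\mathbb M$ be Mitchell's forcing [15], in the presentation of [1]. Its conditions are pairs $(p,f)$, where $p\in\mathrm{Add}(\omega,\kappa)$, $f$ is a countable partial function on $\kappa$, and $f(\alpha)$ is an $\mathrm{Add}(\omega,\alpha)$-name for a condition in $\mathrm{Add}(\omega_1,1)$. We have $(p',f')\le(p,f)$ if $p'\le p$, $\operatorname{dom}f'\supseteq\operatorname{dom}f$, and $p'{\restriction}\alpha\Vdash f'(\alpha)\le f(\alpha)$ for all $\alpha\in\operatorname{dom}f$.

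We use the following standard facts.

- $\mathbb M\subseteq V_\kappa$ is $\kappa$-cc, preserves $\omega_1$, and forces $2^{\aleph_0}=2^{\aleph_1}=\aleph_2=\kappa$. All new countable sequences of ordinals are added by its Cohen part [1, 15].
- Let $\lambda>\kappa$ be inaccessible, let $\mathbb M_\lambda$ be the corresponding poset, and let $G$ be $\mathbb M$-generic. In $V[G]$, the quotient $\mathbb M_\lambda/G$ is a projection of $\mathrm{Add}(\omega_1,1)\times E\times\mathbb C$. Here $\mathbb C=\mathrm{Add}(\omega,[\kappa,\lambda))$, and $E$ is the $\omega_1$-closed countable-support product of the term posets at coordinates above $\kappa$. The first factor is coordinate $\kappa$, so its generic belongs to the extension by the quotient. This is the product analysis of [1], with coordinate $\kappa$ written separately.
- $\mathbb C$ has the $\omega_1$-approximation property: it adds no new set of ordinals whose intersection with each countable ground-model set is in the ground model [15, 19].

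Let $G$ be $\mathbb M$-generic and let $H$ be generic for the poset $Q$ of $V[G]$. Put $V^*=V[G][H]$. By Lemma 4, it remains to verify the tree properties in $V^*$.

Consider an elementary embedding $j:M\to N$ in $V$ with critical point $\kappa$. Here $M$ and $N$ are transitive and closed under sequences of length $<\kappa$. Either $M=V$, or $M$ is a model of $\mathrm{ZFC}^-$ of size $\kappa$ containing $V_\kappa$ and names for $\mathbb B$ and $Q$. The models $M[G]$, $N[G]$ and $V[G]$ have the same $H(\kappa)$, so they compute $Q$ and $D$ in the same way.

**Lifting $j$.** In $N[G]$, analyze $j(\mathbb M)/G$ as above. The resulting poset $E$ is $\omega_1$-closed in $V[G]$, because $N[G]$ is closed there under countable sequences. Force over $V^*$ with $T\times E\times\mathbb C$, obtaining $K\times e\times c$.

By Lemma 3 in $N[G]$, the filter $H*K$ is interdefinable over $N[G]$ with a generic for $\mathrm{Add}(\omega_1,1)$. Together with $e\times c$, this generic projects to an $N$-generic $G'\subseteq j(\mathbb M)$ extending $G$. We have $H,K\in N[G']$, and $j$ lifts to $j:M[G]\to N[G']$.

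The conditions in $H$ and the threads in $K$ belong to $H(\kappa)$, so $j$ fixes them. In $N[G']$, add to $\bigcup H$ a level $F_{\kappa+\omega}$ as in construction (iii). The result $q^*$ is a condition in $j(Q)$. The requirements below $\kappa$ hold because $H=j''H\subseteq j(Q)$, and $K$ witnesses (S2) at $\kappa$. Forcing with $j(Q)$ below $q^*$ gives $H'$ and a further lift
$$j:M[G][H]\to N[G'][H'].$$

**Pulling back.** We claim:

$(\dagger)$ Let $\theta<j(\kappa)$ and let $d\subseteq\theta$ belong to $N[G'][H']$. Suppose $\langle S_z:z\in[\theta]^{\le\omega}\rangle\in V^*$, with $|S_z|\le\aleph_1$ and $d\cap z\in S_z$ for all $z$. Then $d\in V^*$.

In $N[G']$ we have $|\theta|\le\aleph_1$, and $j(Q)$ adds no $\omega_1$-sequences. So $d\in N[G']\subseteq V^*[K\times e][c]$. By Lemma 2(a) and the approximation property of $\mathbb C$, we get $d\in V^*[K\times e]$. Finally, $2^{\aleph_0}=\aleph_2$ in $V^*$, so Lemma 2(b), applied with ground model $V[G]$, gives $d\in V^*$.

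**Trees.** Let $S\in V^*$ be a $\kappa$-tree. We may assume that its $\alpha$-th level is contained in the interval $[\omega_1\cdot\alpha,\omega_1\cdot(\alpha+1))$. By weak compactness, choose $j:M\to N$ as above with a name for $S$ in $M$, and lift it. Then $j(S){\restriction}\kappa=S$. The predecessors of a node on level $\kappa$ of $j(S)$ form a cofinal branch $d$ through $S$. Apply $(\dagger)$ with the sets $S_z$ from the proof of Lemma 2(c). It gives $d\in V^*$. Thus $V^*\models\mathrm{TP}(\aleph_2)$.

**The supercompact case.** A list $\vec d=\langle d_y:y\in[\theta]^{<\kappa}\rangle$ with $d_y\subseteq y$ is *thin* if $|\{d_y\cap w:y\supseteq w\}|<\kappa$ for club many $w$. The principle $\mathrm{ITP}(\kappa)$ says that for every $\theta\ge\kappa$ and every thin list, some $d\subseteq\theta$ satisfies $d\cap y=d_y$ for stationarily many $y$.

Given a thin list in $V^*$, lift a $2^\theta$-supercompactness embedding $j:V\to N$ as above. Put
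$$d^*=j(\vec d)_{j''\theta},\qquad d=\{\alpha<\theta:j(\alpha)\in d^*\}.$$
For countable $z$, choose $w\supseteq z$ witnessing thinness, and let $S_z=\{d_y\cap z:y\supseteq w\}$. Since $j(w)=j''w\subseteq j''\theta$, we have $d^*\cap j(z)\in j(S_z)=j''S_z$. Hence $d\cap z\in S_z$, and $(\dagger)$ gives $d\in V^*$.

Now $j''\theta\in j(\{y:d\cap y=d_y\})$. Also $j''\theta\in j(Z)$ for every club $Z\in V^*$, since $j''Z\in N[G']$ is a directed subset of $j(Z)$ of size $<j(\kappa)$ with union $j''\theta$. So $\{y:d\cap y=d_y\}$ is stationary in $V^*$. This proves Theorem A. ∎

## 4. Proof of Theorem B

Let $\kappa=\kappa^{<\kappa}$ be uncountable. For sections $s,t$ with ordinal domains $\alpha\le\beta$, put $s*t=s\cup t{\restriction}[\alpha,\beta)$.

A condition in $Q_\kappa$ is a sequence $q=\langle F_\alpha:\alpha\le\gamma_q\rangle$ with $\gamma_q<\kappa$. Each $F_\alpha$ is a nonempty set of fewer than $\kappa$ sections with domain $\alpha$. For $\alpha<\beta\le\gamma_q$, $s\in F_\alpha$ and $t\in F_\beta$, we require
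$$t{\restriction}\alpha\in\overline{F_\alpha},\qquad s*t\in F_\beta,\qquad s^\frown0,\ s^\frown1\in F_{\alpha+1}.$$
The order is end-extension. By taking common refinements of partitions, the same three properties hold with $\overline F$ in place of $F$ throughout.

As before, let $T$ be the union of the $\overline{F_\alpha}$ along the generic filter. Let $\mathrm{Top}(q)=\overline{F_{\gamma_q}}$ and $D=\{(q,t):t\in\mathrm{Top}(q)\}$.

**Lemma 5.** *$Q_\kappa$ preserves cardinals and adds no new sequences of ordinals of length $<\kappa$. The pair $(Q_\kappa,\dot T)$ is $\nu$-good for every infinite $\nu<\kappa$. The set $D$ is $\kappa$-closed and dense in $Q_\kappa*\dot T$, and it is forcing equivalent to $\mathrm{Add}(\kappa,1)$.*

*Proof.* A condition of height $\gamma$ extends by setting $F_{\gamma+1}=\{s^\frown0,s^\frown1:s\in F_\gamma\}$. Any $s\in\overline{F_\alpha}$ with $\alpha\le\gamma_q$ extends to $s*t\in\mathrm{Top}(q)$, for any $t\in F_{\gamma_q}$.

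Suppose $\langle q_\xi\rangle$ is decreasing, of length $<\kappa$, and its heights have an unattained supremum $\gamma$. Let $Y$ be a nonempty set of fewer than $\kappa$ sections, each the union of an increasing sequence $t_\xi\in\mathrm{Top}(q_\xi)$ defined on a tail. Put
$$F_\gamma=\Big\{s*t:\ t\in Y,\ s\in\bigcup_{\alpha<\gamma}F_\alpha\Big\}.\tag{2}$$
This set has size $<\kappa$. It contains $Y$, because $F_0=\{\emptyset\}$. A restriction of $s*t$ is either a restriction of $s$ or of the form $s*(t{\restriction}\beta)$. Also $s'*(s*t)$ is either $s'*t$ or $(s'*s)*t$. So (2) defines a lower bound.

This proves (G2) and the $\kappa$-closure of $D$. Since $D$ projects onto $Q_\kappa$, the latter adds no sequences of length $<\kappa$, and conditions of arbitrarily large height are dense. Now (G1) and the density of $D$ follow from the first paragraph. Both posets have size $\kappa$, and $D$ is atomless and separative, so Fact 1 applies. ∎

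For a new real $x$, identify $t^x$ with its characteristic function on $\operatorname{dom}t$. By (1), $T^x$ is a subtree of $2^{<\kappa}$ whose $\alpha$-th level is $F_\alpha^x$. Its levels are therefore nonempty and of size $<\kappa$. Every node has two immediate successors.

**Lemma 6.** *Let $H$ be $Q_\kappa$-generic. In $V[H]$, let $R$ be a poset of size $<\kappa$ and let $\dot x$ be an $R$-name for a new real. Then $R$ forces that $T^{\dot x}$ is a $\kappa$-Suslin tree.*

*Proof.* By Lemma 5 we may assume $R,\dot x\in V$. Suppose $(q,r_0)\in Q_\kappa\times R$ forces that $\dot A$ is a maximal antichain in $T^{\dot x}$. We find an extension forcing $|\dot A|<\kappa$. As the tree splits at every node, this suffices.

We build a strictly decreasing sequence $(q_n,t_n)$ in $D$ with $q_0=q$. Given $(q_n,t_n)$, a section $s$ in some $F_\alpha$ of $q_n$, and $r\le r_0$, consider the set of $(q',t')\le(q_n,t_n)$ such that, for some $r'\le r$,
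$$(q',r')\Vdash(s*t')^{\dot x}\text{ extends a member of }\dot A.$$

This set is open. To see that it is dense below $(q_n,t_n)$, take any $(q',t')\le(q_n,t_n)$. By maximality of $\dot A$, there are $(q'',r')\le(q',r)$ and $u\in\mathrm{Top}(q'')$ such that $(q'',r')$ forces $u^{\dot x}$ to extend both $(s*t')^{\dot x}$ and a member of $\dot A$. Put $t''=t'*u$. Then $(q'',t'')\le(q',t')$, and $(q'',r')$ forces $(s*t'')^{\dot x}=u^{\dot x}$.

There are fewer than $\kappa$ pairs $(s,r)$, so we can choose $(q_{n+1},t_{n+1})$ in all these sets. Finally, form a lower bound $q_\omega$ by (2) with $Y=\{\bigcup_nt_n\}$. Then $(q_\omega,r_0)$ forces that every node on level $\gamma_{q_\omega}$ extends a member of $\dot A$. So $\dot A$ has no members above that level. ∎

Now assume the hypotheses of Theorem B, with $\nu$ infinite, and let $H$ be $Q_\kappa$-generic. Let $S\in V[H]$ be a $\kappa$-tree and let $K$ be $T$-generic over $V[H]$. By Lemma 5, $V[H][K]$ is an $\mathrm{Add}(\kappa,1)$-extension of $V$, so $S$ has a cofinal branch there. The levels of $S$ have size $<\kappa\le\nu^{\aleph_0}$, so by Lemma 2(c) the branch lies in $V[H]$. Thus $V[H]\models\mathrm{TP}(\kappa)$, and Lemma 6 completes the proof. ∎

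## 5. Proof of Theorem C

We have $\aleph_\omega^{\aleph_0}\ge\aleph_{\omega+1}$. So by Theorem B it suffices to produce a model in which $\aleph_\omega$ is a strong limit, $2^{\aleph_\omega}=\aleph_{\omega+1}$, and $\mathrm{Add}(\aleph_{\omega+1},1)$ forces $\mathrm{TP}(\aleph_{\omega+1})$.

Let $\kappa_0<\kappa_1<\cdots$ be supercompact. By Laver's preparation, assume that $\kappa_0$ remains supercompact after any $\kappa_0$-directed closed forcing. Put $\mu=\sup_n\kappa_n$ and $\kappa=\mu^+$.

Let $W$ be the extension by the full-support iteration of the collapses $\mathrm{Col}(\kappa_n,{<}\kappa_{n+1})$. Let $W_1$ be an $\mathrm{Add}(\kappa,1)$-extension of $W$. In both models $\kappa_0$ is supercompact, $\kappa_n=\kappa_0^{+n}$, $\mu$ is a strong limit, and $\kappa=\mu^+$. Also $2^\mu=\kappa$, by Solovay's theorem that SCH holds above a supercompact cardinal.

Lemmas 7–9 follow arguments of Magidor–Shelah [14] and Neeman [16]; see also [4, 11]. We include proofs for the model we need.

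A *narrow system* consists of a set $I\times\tau$, with $I\subseteq\kappa$ unbounded and $\tau<\mu$ an infinite cardinal, and at most $\tau$ transitive relations on it, such that:

- each relation strictly increases the first coordinate;
- in each relation, any two predecessors of a point are comparable;
- for $\alpha<\beta$ in $I$, some $(\alpha,\zeta)$ is below some $(\beta,\zeta')$ in one of the relations.

A *branch* is a chain in one of the relations. It is *cofinal* if it meets unboundedly many levels. We use the following result of Lambie-Hanson [11, Lemma 4.3]: if a $\tau^+$-closed forcing adds $\tau$ branches that together meet every level, then the system has a cofinal branch in the ground model.

**Lemma 7.** *In $W_1$, every narrow system has a cofinal branch.*

*Proof.* Choose $n$ with $\tau<\kappa_n$. Write $W_1=V_n[g][h]$, where $V_n$ is the extension by the first $n$ collapses, $g$ is generic for $\mathrm{Col}(\kappa_n,{<}\kappa_{n+1})$, and $h$ is generic for the remaining forcing $R$. The poset $R$ is $\kappa_{n+1}$-directed closed. In $V_n$, take a $\chi$-supercompactness embedding $j:V_n\to N$ with critical point $\kappa_{n+1}$, for sufficiently large $\chi$.

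By Magidor's absorption lemma [13, Lemma 3], $\mathrm{Col}(\kappa_n,{<}\kappa_{n+1})*\dot R$ embeds into $\mathrm{Col}(\kappa_n,{<}j(\kappa_{n+1}))$, extending the inclusion, with $\kappa_n$-closed quotient. Force with this quotient, and then with $j(R)$ below a lower bound of $j''h$. This is a $\kappa_n$-closed forcing over $W_1$, and it lifts $j$ to $W_1$.

Choose $\delta\in j(I)$ above $\sup j''\kappa$. For each relation $\prec$ of the system and each $\xi<\tau$, the set
$$\{(\alpha,\zeta):(j(\alpha),\zeta)\mathrel{j(\prec)}(\delta,\xi)\}$$
is a branch. These branches together meet every level, so Lambie-Hanson's lemma applies. ∎

For infinite cardinals $\rho<\kappa_0$, let
$$L_\rho=\mathrm{Col}(\omega,\rho^{+\omega})\times\mathrm{Col}(\rho^{+\omega+1},{<}\kappa_0).$$
This homogeneous poset has size $\kappa_0$ and forces $\kappa=\aleph_{\omega+1}$.

**Lemma 8.** *For some $\rho$, the poset $L_\rho$ forces $\mathrm{TP}(\kappa)$ over $W_1$.*

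*Proof.* Otherwise, for each $\rho$ choose an $L_\rho$-name $\dot S_\rho$ for a $\kappa$-Aronszajn tree with $\alpha$-th level contained in $\{\alpha\}\times\mu$. Let $j:W_1\to N$ be a $\kappa$-supercompactness embedding with critical point $\kappa_0$. Then
$$j(L)_{\kappa_0}=\mathrm{Col}(\omega,\mu)\times\mathrm{Col}(\kappa,{<}j(\kappa_0)).$$
Fix a name $\dot v$ for a node of $j(\dot S)_{\kappa_0}$ on level $\sup j''\kappa$. For $\alpha<\kappa$, choose a condition $(c_\alpha,e_\alpha)$ deciding its predecessor on level $j(\alpha)$ to be $(j(\alpha),\zeta_\alpha)$. By $\kappa$-closure we can make the $e_\alpha$ decreasing. There are $c$, $n$ and an unbounded $I\subseteq\kappa$ such that $c_\alpha=c$ and $\zeta_\alpha<j(\kappa_n)$ for all $\alpha\in I$.

For $\alpha<\beta$ in $I$, the condition $(c,e_\beta)$ forces $(j(\alpha),\zeta_\alpha)$ below $(j(\beta),\zeta_\beta)$. By elementarity, there are $\rho<\kappa_0$, $l\in L_\rho$ and $\zeta,\zeta'<\kappa_n$ such that $l$ forces $(\alpha,\zeta)$ below $(\beta,\zeta')$ in $\dot S_\rho$.

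So the relations "$l$ forces $u$ below $v$ in $\dot S_\rho$", indexed by the pairs $(\rho,l)$, form a narrow system on $I\times\kappa_n$. By Lemma 7 it has a cofinal branch. Hence some $l$ forces that some $\dot S_\rho$ has a cofinal branch, a contradiction. ∎

Fix such a $\rho$ and write $L=L_\rho$. By homogeneity, $\mathrm{Add}(\kappa,1)^W\times L$ forces $\mathrm{TP}(\kappa)$ over $W$. It remains to replace $\mathrm{Add}(\kappa,1)^W$ by the poset $\mathrm{Add}(\kappa,1)$ of $W^L$.

**Lemma 9.** *In any model where $\mu$ is singular of cofinality $\omega$, $\kappa=\mu^+$, $|L|<\mu$ and $E$ is $\kappa$-closed, forcing with $E$ after $L$ adds no cofinal branch to a $\kappa$-tree of the $L$-extension.*

*Proof.* Suppose $(l_0,e)$ forces that $\dot d$ is a new cofinal branch. Given $l\le l_0$ and $e_0,e_1\le e$, there are $l'\le l$ and $e_i'\le e_i$ such that $(l',e_0')$ and $(l',e_1')$ put different nodes of one level into $\dot d$. Indeed, in the $L$-extension two extensions of $e_0$ disagree on some level, and we can extend $e_1$ to decide that level.

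Use $\kappa$-closure to run through all $l\le l_0$ and all pairs of indices below $\mu$. Below any $e'\le e$ we obtain conditions $e_i$, $i<\mu$, and a level $\alpha<\kappa$ such that $l_0$ forces any two of the $e_i$ to disagree about $\dot d$ below $\alpha$.

Repeat this along $\mu^{<\omega}$, and take lower bounds along the $\mu^{\aleph_0}\ge\kappa$ ground-model paths. In the $L$-extension these conditions yield $\kappa$ different nodes on a single level, a contradiction. ∎

**Lemma 10.** *In the extension of $W$ by $L$, the poset $\mathrm{Add}(\kappa,1)$ forces $\mathrm{TP}(\kappa)$.*

*Proof.* In $W$, let $\mathbb A$ be the Boolean completion of $L$, so $|\mathbb A|<\mu$. For nonzero $c\in\mathbb A$, let $P_c=(\mathbb A{\restriction}c)^{<\kappa}$, ordered by end-extension. By Fact 1, $P=P_1$ is equivalent to $\mathrm{Add}(\kappa,1)$. Let $\Phi:\kappa\to\mathbb A$ and $l\subseteq\mathbb A$ be mutually generic for $P$ and $\mathbb A$. Then $W[\Phi][l]\models\mathrm{TP}(\kappa)$.

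For an $\mathbb A$-valued sequence $f$, let $f\wedge c$ be the pointwise meet. Let $f/l$ be the binary sequence with value $1$ exactly where $f(\alpha)\in l$. Put $g=\Phi/l$.

The sequence $g$ is $\mathrm{Add}(\kappa,1)$-generic over $W[l]$. To see this, take $f\in P$ and an $\mathbb A$-name for a dense open set. Choose a name $\dot\sigma$ for an extension of $f/l$ in that set. Since $|\mathbb A|<\kappa$, we can pad $\dot\sigma$ to a fixed length. Then $f'(\alpha)=[\![\dot\sigma(\alpha)=1]\!]$ defines an extension of $f$ with $f'/l$ forced to equal $\dot\sigma$.

By homogeneity, it suffices to prove $\mathrm{TP}(\kappa)$ in $W[l][g]$. Let $S$ be a $\kappa$-tree there, with underlying set $\kappa$. Let $d\in W[\Phi][l]$ be a cofinal branch, with name $\dot d$. We show that $d\in W[l][g]$.

For $c\ne0,1$, the map $f\mapsto(f\wedge c,f\wedge\neg c)$ densely embeds $P$ into $P_c\times P_{\neg c}$. If $c\in l$, then $S\in W[\Phi\wedge c][l]$, and $P_{\neg c}$ is $\kappa$-closed in $W[\Phi\wedge c]$. By Lemma 9,
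$$d\in W[\Phi\wedge c][l]\quad\text{for every }c\in l.\tag{3}$$

Call a condition $(f,c')$ *$c$-local* if there is a $(P_c\times\mathbb A)$-name $\dot d_c$ such that $(f,c')$ forces $\dot d$ to be the value of $\dot d_c$ under $(\Phi\wedge c,l)$. There are fewer than $\kappa$ pairs $(c,c')$. So by closure and genericity, there is an initial segment $f_0$ of $\Phi$ such that, for each pair, either $(f_0,c')$ is $c$-local or no $(f,c')$ with $f\supseteq f_0$ is. By (3), for every $c\in l$ there is a nonzero $c'\le c$ such that $(f_0,c')$ is $c$-local.

We claim that
$$y\in d\iff\exists f\supseteq f_0\ \exists c\in l\ \big(f/l\subseteq g\text{ and }(f,c)\Vdash y\in\dot d\big).$$
This defines $d$ in $W[l][g]$. The forward implication is clear.

Conversely, suppose that $f,c$ are witnesses but $y\notin d$. Choose an initial segment $f'$ of $\Phi$ longer than $f$, and shrink $c$ within $l$, so that $(f',c)\Vdash y\notin\dot d$ and $c$ forces $f/l\subseteq f'/l$. The latter means that $f\wedge c\subseteq f'\wedge c$. Choose a nonzero $c'\le c$ such that $(f_0,c')$ is $c$-local, with witness $\dot d_c$. Then
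$$(f\wedge c,c')\Vdash y\in\dot d_c,\qquad(f'\wedge c,c')\Vdash y\notin\dot d_c.$$
The second condition extends the first, a contradiction. ∎

In the extension of $W$ by $L$, the cardinal $\mu=\aleph_\omega$ is a strong limit and $2^\mu=\kappa=\aleph_{\omega+1}$. Lemma 10 and Theorem B now give Theorem C. ∎

## 6. Proof of Theorem D

Let $\lambda$ be inaccessible. After a small forcing we may assume CH. Let $Q=Q_{\omega_1}$ and $T$ be as in §4. We add $\lambda$ branches to $T$ with countable support, as in Stewart's forcing for a Kurepa tree.

For nonempty $I\subseteq\lambda$, let $T_I$ consist of the sections $t$ with domain $J\times\alpha$, where $J\subseteq I$ is nonempty and countable, $0<\alpha<\omega_1$, and each *row* $t(i,\cdot)$ belongs to $\overline{F_\alpha}$. This set is closed under gluing. Let $\mathrm{Top}_I(q)$ consist of such sections with $\alpha=\gamma_q$, and put
$$D_I=\{(q,t):t\in\mathrm{Top}_I(q)\}.$$

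The poset $D_I$ is $\omega_1$-closed. Given a decreasing sequence, take the union of the sections. If the heights are not eventually constant, apply (2) with $Y$ the set of rows of this union.

For $0<\beta<\lambda$, the pair $(D_\beta,\dot T_{[\beta,\lambda)})$ is $\omega$-good, with $\mathrm{Top}(q,t)=\mathrm{Top}_{[\beta,\lambda)}(q)$. For (G1), extend all rows to the top level and add rows to obtain a common domain. For (G2), argue as for closure, putting into $Y$ also the rows of the countably many additional unions. Splitting the rows at $\beta$ shows that $D_\lambda$ is forcing equivalent to $D_\beta*\dot T_{[\beta,\lambda)}$. These definitions and facts are unchanged in extensions with no new countable sequences.

Let $G\times K$ be generic for $\mathrm{Col}(\omega_1,{<}\lambda)\times D_\lambda$, and put $V^*=V[G\times K]$. This product is $\omega_1$-closed. It is $\lambda$-cc by the $\Delta$-system lemma, since two conditions of $D_\lambda$ with the same $q$ that agree on their common rows are compatible. So $V^*$ satisfies CH and $\lambda=\aleph_2$.

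**There are no Kurepa trees in $V^*$.** Let $S\in V^*$ be a tree of height $\omega_1$ with countable levels and underlying set $\omega_1$. By the chain condition, $S$ belongs to $V'=V[G{\restriction}\beta][K{\restriction}\beta]$ for some $\beta<\lambda$. The model $V^*$ is a generic extension of $V'$ by
$$T_{[\beta,\lambda)}\times\mathrm{Col}(\omega_1,[\beta,\lambda)).$$
Apply Lemma 2(c) with ground model $V[G{\restriction}\beta]$. It shows that every cofinal branch through $S$ lies in $V'$. Since $(2^{\aleph_1})^{V'}<\lambda$, the tree $S$ has at most $\aleph_1$ cofinal branches in $V^*$.

**Every new real gives a Kurepa tree.** Let $x$ be a new real in an outer model of $V^*$ with the same $\aleph_1$ and $\aleph_2$. By (1), $T^x$ has height $\omega_1$ and countable levels. The filter $K$ gives rows $k_i:\omega_1\to\mathbb B$ for $i<\lambda$, and each $k_i^x$ determines a cofinal branch through $T^x$. For $i\ne i'$, a density argument gives an $\alpha$ with $k_i(\alpha)=0$ and $k_{i'}(\alpha)=1$. So these $\aleph_2$ branches are distinct, and $T^x$ is a Kurepa tree. ∎
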